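\documentclass[12pt,reqno]{amsart}
\usepackage{amsmath,amssymb,amsthm}
\usepackage[margin=1.1in]{geometry}

\newcommand{\F}{\mathcal F}
\newcommand{\cO}{\mathcal O}
\newcommand{\IP}{\mathbf P}
\newcommand{\IC}{\mathbf C}
\newcommand{\IZ}{\mathbf Z}
\newcommand{\IQ}{\mathbf Q}
\newcommand{\ve}{\varepsilon}
\newcommand{\Cl}{\operatorname{Cl}}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\theoremstyle{definition}
\newtheorem{remark}[theorem]{Remark}
\newtheorem{subsct}[theorem]{}

\begin{document}
\title{Bounds on thresholds of foliations of surfaces}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
The threshold of a foliation $\F$, with canonical singularities, of a
smooth complex projective surface $Y$ is the least $t\ge0$ such that
$K_Y+tK_\F$ is pseudo-effective. For foliations of general type, the best
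known bound on it is $12$. This paper lowers the bound to $6$, apart from
exactly three foliations. They come from the differential equations
$u'''=u^2$, $u''''=u^2$, and $u'''=u^3$, and their thresholds are $12$,
$10$, and $15/2$. The value $6$ is attained by uncountably many foliations,
no two of them birational.
\end{abstract}

\subjclass[2020]{37F75 (primary), 14E30, 14J26, 32S65 (secondary)}
\keywords{Foliations, adjoint divisors, Dedekind sums}
\maketitle

\section{Introduction}

How large a multiple of the canonical class of a foliation must be added to
the canonical class of the surface in order to make the sum
pseudo-effective? The question grew out of the Poincar\'e problem. There,
bounds on the degree of an algebraic leaf in terms of its genus are obtained
from sections of such sums.

Let $\F$ be a foliation, with canonical singularities, of a smooth
projective surface $Y$. Let $\alpha(\F)$ be the least $t\ge0$ such that
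$K_Y+tK_\F$ is pseudo-effective, and call it the \emph{threshold} of $\F$.
It is a birational invariant, and it is finite if $\F$ is of general type.
It was introduced, in another normalization, by Pereira and Svaldi
\cite{PS}, Section~3.

For foliations of general type, Spicer and Svaldi \cite{SS}, Theorem~1.4,
proved that $\alpha(\F)$ has a universal bound, and they asked for an
effective one. Vassiliadis \cite{V} studied the set of all thresholds, and
gave an explicit, but enormous, bound. The best result to date is Theorem~A
of the recent preprint \cite{T}, which gives
	$$\alpha(\F)\le12$$
whenever $K_Y+tK_\F$ is big for large $t$. There remains the problem of
finding which large thresholds occur, and for which foliations.

This note solves that problem down to the first value taken by infinitely
many foliations. The main result is Theorem~3.4. It asserts that, if
$6<\alpha(\F)<\infty$, then
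	$$\alpha(\F)=12,\quad 10,\quad\text{or}\quad 15/2,$$
and that each of these values is taken by just one foliation, up to
birational equivalence. The three foliations are obtained by dividing out
the scaling symmetry from the equations
	$$u'''=u^2,\qquad u''''=u^2,\qquad u'''=u^3;$$
the second equation is first restricted to the zero level of its energy.
For every other foliation of general type, $K_Y+6K_\F$ is pseudo-effective,
and $K_\F+\ve K_Y$ is big for $0\le\ve<1/6$. By Proposition~3.5, the number
$6$ cannot be lowered by allowing more exceptions, even countably many.

The proof has three parts. First, the minimal model program of \cite{SS}
leads to a surface $X$ of Picard number $1$ on which
$-K_X\equiv\alpha K_\F$. The sheaves $\cO_X(-mK_\F)$ have no cohomology for
$0<m<\alpha$, and Theorem~2.5 turns this vanishing into bounds on the
weights of the singular points of $X$. Second, Noether's formula and the
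reciprocity law for Dedekind sums reduce the possible weights to three
triples; see Proposition~3.3. Third, each triple determines the graded ring
of $X$, and then the derivation that defines $\F$.

The relation to earlier work is discussed further in Remark~3.6. The ground
field is $\IC$ throughout.

\section{Bounds on the threshold}

\begin{subsct} \emph{Foliations and thresholds.}
Let $X$ be a normal projective surface with at worst quotient singularities;
equivalently, $X$ is klt. A \emph{foliation} $\F$ of $X$ is a saturated
subsheaf of rank $1$ of the tangent sheaf. This subsheaf is of the form
$\cO_X(-K_\F)$ with $K_\F$ a Weil divisor. Use the same letter $\F$ on all
birational models of $X$, and set
	$$K_t:=K_X+tK_\F.$$

Given an exceptional prime divisor $E$ over $X$, let $a_X(E)$ and $a_\F(E)$
be the discrepancies of $K_X$ and $K_\F$ along $E$. By definition, $\F$ has
\emph{canonical} singularities if $a_\F(E)\ge0$ for all $E$. Call $(X,\F)$
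\emph{$t$-canonical} if
	$$a_X(E)+t\,a_\F(E)\ge0\quad\text{for all }E.$$

By Seidenberg's theorem, $\F$ has a smooth model $Y$ on which its
singularities are reduced, and so canonical; see \cite{B}, Chapter~1. Then
$(Y,\F)$ is $t$-canonical for all $t\ge0$. Set
	$$\alpha(\F):=\inf\{\,t\ge0\mid K_t\text{ is pseudo-effective on }Y\,\}.$$
Blowing up $Y$ adds an effective exceptional divisor to the pullback of
$K_t$. Hence $\alpha(\F)$ is the same on all smooth models with canonical
singularities. So is the volume of $K_\F$, called the \emph{volume} of $\F$.
If the volume is positive, then $\F$ is of \emph{general type}.

Suppose $K_\F$ is not pseudo-effective on $Y$. Then $\F$ is a fibration in
rational curves by Miyaoka's theorem, \cite{B}, Chapter~7, and so
$\alpha(\F)=\infty$. Therefore, if $\alpha(\F)$ is finite, then $K_t$ is
pseudo-effective on $Y$ for every $t\ge\alpha(\F)$.
\end{subsct}

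\begin{subsct} \emph{Quotient singularities.}
Let $P\in X$. Near $P$, write $X=(\IC^2,0)/G$, where $G$ is a finite linear
group acting freely off the origin. Call $(\IC^2,0)$ the \emph{chart} at
$P$, and $|G|$ the \emph{order} of $P$. On the chart, $\F$ is generated by a
vector field $\partial$, which vanishes at most at the origin. We may assume
that $G$ acts on $\partial$ through a character $\chi$.

Given $E$ over $P$, set $A(E):=a_X(E)+1$. Set $B(E):=a_\F(E)$ if $E$ is
invariant under $\F$, and $B(E):=a_\F(E)+1$ if not. When $G$ is trivial,
$-B(E)$ is the order of $\partial$ along $E$ as a section of the logarithmic
tangent sheaf. Logarithmic tangent sheaves are preserved by a cover ramified
along $E$. Hence, on passing from $E$ to a divisor over the chart that lies
above $E$, both $A$ and $B$ are multiplied by the ramification index.

Let $D$ be a Weil divisor on $X$. On the chart at $P$, it corresponds to a
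trivial line bundle, on whose generator $G$ acts through a character
$\chi_D$. The Riemann--Roch theorem for orbifolds \cite{K} says
$$\chi(\cO_X(D))=\frac{D(D-K_X)}2+\frac{K_X^2+e_{\rm orb}}{12}
 +\sum_P\frac1{|G|}\sum_{g\ne1}\frac{\chi_D(g)}{\det(1-g)}.\eqno(2.2.1)$$
Here $g$ acts by pullback, both on the generator and on the linear
functions, and $e_{\rm orb}:=e_{\rm top}(X)-\sum_P(1-1/|G|)$.

Finally, if $D-K_X$ is ample, then $\chi(\cO_X(D))=h^0(\cO_X(D))$ by the
Kawamata--Viehweg vanishing theorem.
\end{subsct}

\begin{lemma}
Assume $(X,\F)$ is $t$-canonical with $t\ge5$. Then each singular point $P$
of $X$ is of one of the following kinds.

\textup{(a)} The chart has coordinates $x,\,y$ with
$\partial=\partial/\partial x$, and $G$ is the group of $r$th roots of unity
$\zeta$, acting by $x\mapsto\zeta^{-k}x$ and $y\mapsto\zeta y$. Here $0<k<r$,
and $k$ is prime to $r$. Moreover, if $qk\equiv1\pmod r$ and $0<q<r$, then
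	$$q\le t+1.\eqno(2.3.1)$$

\textup{(b)} The character $\chi$ is trivial, and $P$ is a Du Val point.

\textup{(c)} The character $\chi$ has order $2$, and every $g$ with
$\chi(g)=-1$ has trace $0$.
\end{lemma}

\begin{proof}
First, suppose $\partial(0)\ne0$. Then $G$ preserves the line spanned by
$\partial(0)$, and so a complementary line too. Since $G$ acts freely off
the origin, it acts faithfully on both lines; hence, it is cyclic. The flow
of $\partial$, starting from the second line, provides coordinates as in
(a).

Give $x$ the weight $1/r$, and $y$ the weight $(r-q)/r$. The invariant
monomials have integral weights, and $x^r$ has weight $1$. So these weights
define a divisor $E$ over $P$, with $A(E)=(1+r-q)/r$ and $B(E)=1/r$. This
$E$ is invariant, as the first integral $y^r$ vanishes along it. Hence
$a_X(E)+t\,a_\F(E)=(1-q+t)/r$, and (2.3.1) follows.

Next, suppose $\partial(0)=0$, and let $\Lambda$ be the linear part of
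$\partial$. By \S\,2.2, we have $A+tB>0$ for every divisor over the origin
of the chart. If $\Lambda=0$, then the ordinary blowup has $A=2$ and
$B\le-1$. If $\Lambda=y\,\partial/\partial x$, then the blowup with weights
$2,\,3$ on $x,\,y$ has $A=5$ and $B\le-1$. Both are impossible as $t\ge5$.
So $\Lambda$ has a nonzero eigenvalue.

If $\chi$ is trivial, then $\partial$ descends to $X$. Its flow lifts to the
minimal resolution of $P$, and so $\partial$ lifts too. Thus $a_\F(E)\le0$
for every exceptional curve $E$ of that resolution. Hence $a_X(E)\ge0$, and
(b) holds.

Otherwise, take $g$ with $\chi(g)\ne1$. It conjugates $\Lambda$ into
$\chi(g)\Lambda$. So multiplication by $\chi(g)$ permutes the eigenvalues of
$\Lambda$. Hence they are opposite, $\chi(g)=-1$, and $g$ interchanges the
two eigenlines. Thus (c) holds.
\end{proof}

\begin{proposition}
Let $\F$ be a foliation, with canonical singularities, of a smooth
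projective surface $Y$. Set $\alpha:=\alpha(\F)$, and assume
$5<\alpha<\infty$. Then there is a birational morphism $Y\to X$, where $X$
has quotient singularities and Picard number $1$, such that $(X,\F)$ is
$\alpha$-canonical, $K_\F$ is ample on $X$, and
	$$-K_X\equiv\alpha K_\F.$$
\end{proposition}

\begin{proof}
Spicer and Svaldi \cite{SS}, Theorems~1.1 and~3.1, proved that the minimal
model program for $K_\F+\ve K_Y$ can be run whenever $0<\ve<1/5$, and that
it ends on a klt surface. Take $\ve:=1/\alpha$. As $K_\alpha$ is
pseudo-effective, we obtain a composition $Y\to X$ of $K_\alpha$-negative
contractions such that $K_\alpha$ is nef on $X$. These contractions are also
$K_t$-negative for $t$ near $\alpha$. So $X$ has the following properties:
it is klt, $(X,\F)$ is $\alpha$-canonical, $K_\alpha$ is nef, and $K_t$ is
not pseudo-effective for $t$ slightly less than $\alpha$.

Any $X$ with these properties has a $K_X$-negative extremal ray on which
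$K_\alpha$ vanishes. Indeed, by the cone theorem, \cite{KM}, Theorem~3.7,
each $K_X$-negative extremal ray is spanned by a curve $C$ with
$0<-K_X\cdot C\le4$. Intersection numbers on $X$ have bounded denominators.
So those numbers $K_\alpha\cdot C$ that are nonzero exceed a fixed positive
constant. Now,
	$$K_t=(t/\alpha)K_\alpha+(1-t/\alpha)K_X.$$
For $t$ slightly less than $\alpha$, this class is negative on some extremal
ray. That ray must be $K_X$-negative, and its curve $C$ satisfies
$tK_\alpha\cdot C<4(\alpha-t)$. If $t$ is close enough to $\alpha$, then
$K_\alpha\cdot C=0$.

Contract this ray. Suppose the contraction is birational. Then $K_\alpha$ is
the pullback of its image, and, for $t<\alpha$, the divisor $K_t$ exceeds
the pullback of its image. So the new surface has the same properties, and
we may repeat the argument.

Eventually, we reach a contraction of fiber type. If its target were a
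curve, then a general fiber $C$ would lie in the smooth locus, and would
satisfy $K_X\cdot C=-2$ and $K_\F\cdot C=2/\alpha$. But $2/\alpha$ is not an
integer. So the target is a point, and the assertion follows.
\end{proof}

\begin{theorem}
Assume $6<\alpha<\infty$, and take $X$ as in Proposition~\textup{2.4}. Then
$X$ has no point of kind \textup{(c)}. It has $n\ge3$ points of kind
\textup{(a)}, and their fractions $\gamma_i:=k_i/r_i$ can be ordered so that
$\gamma_i>5/6$ for $i>3$ and so that one of the following cases occurs:
\begin{align*}
\textup{(A)}\quad&\tfrac13<\gamma_1\le\tfrac25,\quad
 \tfrac14<\gamma_2\le\tfrac13,\quad\tfrac15<\gamma_3\le\tfrac14,\quad
 \text{and}\quad\alpha\le12;\\
\textup{(B)}\quad&\tfrac25<\gamma_1\le\tfrac12,\quad
 \tfrac14<\gamma_2\le\tfrac13,\quad\tfrac16<\gamma_3\le\tfrac15,\quad
 \text{and}\quad\alpha\le10.
\end{align*}
Furthermore, with $v:=K_\F^2$ and $\sigma:=\alpha+1$, we have
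$$\textstyle v=\sum(1-\gamma_i)-2\quad\text{and}\quad
 \sigma v=\sum(1-1/r_i)-2.\eqno(2.5.1)$$
\end{theorem}

\begin{proof}
Set $p(m):=\chi(\cO_X(-mK_\F))$ and $h:=h^0(\cO_X(K_\F))$. For $m<\alpha$,
the divisor $-mK_\F-K_X$ is ample, and so $p(m)=h^0(\cO_X(-mK_\F))$. Hence
$$p(-1)=h,\qquad p(0)=1,\qquad p(m)=0\ \text{ for }0<m<\alpha.\eqno(2.5.2)$$

Let $c_P(m)$ be the term of $P$ in (2.2.1) for $D:=-mK_\F$. Recall that
$\sum_{\zeta\ne1}\zeta^{-j}/(1-\zeta)=(r-1)/2-j$ for $0\le j<r$, where
$\zeta$ runs over the $r$th roots of unity. So, if $P$ is of kind (a) and
$\gamma:=k/r$, then
$$c_P(m)-c_P(m-1)
 =\frac1r\sum_{\zeta\ne1}
  \frac{\zeta^{mk}(1-\zeta^{-k})}{(1-\zeta^{-k})(1-\zeta)}
 =\frac{r-1}{2r}+m\gamma-\lceil m\gamma\rceil.$$
If $P$ is of kind (b), then $c_P$ is constant.

Suppose $P$ is of kind (c). If $\chi(g)=-1$, then $\det(1-g)=1+\det g$;
hence, the reciprocals of $\det(1-g)$ and $\det(1-g^{-1})$ add up to $1$. So
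$c_P(m)-c_P(0)$ is $-1/2$ for $m$ odd, and $0$ for $m$ even. Two points of
kind (a) with $\gamma=1/2$ make the same contribution. Accordingly, form a
list $\gamma_1,\dots,\gamma_n$ with one entry for each point of kind (a),
and with two entries $1/2$ for each point of kind (c).

Now, (2.2.1) yields
$$\textstyle p(m)-p(m-1)=w+me-\sum\lceil m\gamma_i\rceil,\eqno(2.5.3)$$
where $2w:=\sum(1-1/r_i)-\sigma v$ and $e:=v+\sum\gamma_i$. Let $l$ be the
number of entries greater than $1/2$. Take $m=0,\,1,\,2$ in (2.5.3), and use
(2.5.2). We get
	$$w=1-h,\qquad e=l+1,\qquad n-l=3-h.\eqno(2.5.4)$$
In particular, at most three entries are $\le1/2$. Set
$$\Phi(m):=\sum_{\gamma_i\le1/2}\bigl(\lceil m\gamma_i\rceil-1\bigr)
 -\sum_{\gamma_i>1/2}\lfloor m(1-\gamma_i)\rfloor.$$
Owing to (2.5.4), the right side of (2.5.3) is $m-2-\Phi(m)$. So (2.5.2)
yields
	$$\Phi(m)=m-2\quad\text{for }2\le m<\alpha.\eqno(2.5.5)$$

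Since $\alpha>6$, we get $\Phi(6)-\Phi(3)=3$. But $\Phi(6)-\Phi(3)$ is the
number of entries in $(\frac16,\frac12]$ minus the number in
$(\frac12,\frac56]$. Hence three entries lie in $(\frac16,\frac12]$, the
others exceed $\frac56$, and $h=0$. Then (2.5.4) yields (2.5.1).

Say $\frac12\ge\gamma_1\ge\gamma_2\ge\gamma_3$. The equations $\Phi(3)=1$
and $\Phi(4)=2$ mean
	$$\gamma_1>\tfrac13\ge\gamma_2>\tfrac14\ge\gamma_3.$$
So $\frac12$ occurs at most once, and there is no point of kind (c). The
equation $\Phi(5)=3$ means that exactly one of the inequalities
$\gamma_1>\frac25$ and $\gamma_3>\frac15$ holds. Thus the $\gamma_i$ lie in
the intervals of (A) or of (B).

In case (A), we have $\Phi(12)\le4+3+2<10$. So $\alpha\le12$ by (2.5.5).

In case (B), suppose $\alpha>10$. Then $\Phi(10)=8$, while the first three
entries contribute at most $4$, $3$, and $1$. So $\gamma_2>\frac3{10}$, and
the remaining entries contribute nothing to $\Phi(m)$ for $m\le10$. Next,
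$\Phi(7)=5$ forces $\gamma_1\le\frac37$. But then $\Phi(9)=3+2+1$, contrary
to (2.5.5).
\end{proof}

\section{Thresholds greater than six}

\begin{subsct} \emph{Three foliations.}
Let $x_w$ denote a variable of weight $w$, and set
$\partial_w:=\partial/\partial x_w$. Define three surfaces $X_i$, and three
derivations $\delta_i$ of their graded rings, as follows:
\begin{align*}
X_1&:=\IP(3,4,5),&\delta_1&:=x_4\partial_3+x_5\partial_4+x_3^2\partial_5;\\
X_2&:=\{H=0\}\subset\IP(4,5,6,7),&
 \delta_2&:=x_5\partial_4+x_6\partial_5+x_7\partial_6+x_4^2\partial_7;\\
X_3&:=\IP(3,5,7),&\delta_3&:=x_5\partial_3+x_7\partial_5+x_3^3\partial_7.
\end{align*}
Here $H:=x_5x_7-x_6^2/2-x_4^3/3$; up to a scalar, it is the only form of
weight $12$ killed by $\delta_2$. The $\delta_i$ are the vector fields of
the equations $u'''=u^2$, $u''''=u^2$, and $u'''=u^3$. They are homogeneous
of weights $1$, $1$, and $2$. So each induces a foliation $\F_i$ of $X_i$.

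Let $\mathcal E:=\sum wx_w\partial_w$ be the Euler field. The singular
points of $\F_i$ on the charts are the points where $\delta_i$ is
proportional to $\mathcal E$. There is just one on each $X_i$, and it is a
smooth point of $X_i$. It is represented by a zero of $\delta_i-\mathcal E$,
with $x_3=60$, with $x_4=840$, and with $x_3^2=105$, respectively. There,
the linear part of $\delta_i-\mathcal E$ has the characteristic polynomial
\begin{align*}
(z+3)(z+4)(z+5)-120&=(z-1)(z^2+13z+60),\\
(z+4)(z+5)(z+6)(z+7)-1680&=(z-1)(z+12)(z^2+11z+70),\\
(z+3)(z+5)(z+7)-315&=(z-2)(z^2+17z+105).
\end{align*}
The positive root belongs to the direction of $\mathcal E$, and the root
$-12$ to the direction normal to $\{H=0\}$. So the eigenvalues of $\F_i$ are
the roots of the quadratic factor. Their ratio is not real; hence, the
singularity is reduced.

Each $X_i$ has three singular points. On $X_1$ and $X_3$, they are the
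vertices. On $X_2$, they are the vertices of weights $5$ and $7$ and the
point $x_5=x_7=0$. At each, $\F_i$ is regular on the chart. So $\F_i$ has
canonical singularities on $X_i$, and its volume is $K_{\F_i}^2$. The
fractions $\gamma=k/r$ can be read off from the weights of the local
coordinates. The results are these:
$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|c|c|c|c|c}
 i&\gamma_1,\ \gamma_2,\ \gamma_3&K_{\F_i}&-K_{X_i}&K_{\F_i}^2&\alpha_i\\
 \hline
 1&2/5,\ 1/3,\ 1/4&\cO(1)&\cO(12)&1/60&12\\
 2&1/2,\ 2/7,\ 1/5&\cO(1)&\cO(10)&1/70&10\\
 3&3/7,\ 1/3,\ 1/5&\cO(2)&\cO(15)&4/105&15/2
\end{array}\eqno(3.1.1)$$
Here $\alpha_i$ is defined by $-K_{X_i}\equiv\alpha_iK_{\F_i}$. Since
pushforward preserves pseudo-effectivity, and since $\F_i$ is of general
type,
	$$\alpha_i\le\alpha(\F_i)<\infty.\eqno(3.1.2)$$
\end{subsct}

\begin{lemma}
Given a fraction $\gamma=k/r$ in lowest terms, set
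	$$f(\gamma):=48\gamma-14/r+12\,s(k,r),$$
where $s(k,r):=\frac1{4r}\sum_{j=1}^{r-1}\cot(\pi j/r)\cot(\pi jk/r)$ is the
Dedekind sum. Assume $0<\gamma<1$. Write $qk-k'r=1$ with $0<q<r$, and set
$\gamma^-:=k'/q$ and $\gamma^+:=(k-k')/(r-q)$. Then
	$$f(\gamma)-f(\gamma^+)=1-\frac{(q-7)^2}{r(r-q)}.\eqno(3.2.1)$$
Furthermore, if $\gamma^+<1$, then the integer $q$ of $\gamma^+$ is at most
that of $\gamma$.
\end{lemma}

\begin{proof}
Since $qk\equiv1\pmod r$, we have $s(k,r)=s(q,r)$. The reciprocity law,
\cite{RG}, Chapter~2, says
	$$12\,s(q,r)+12\,s(r,q)=-3+q/r+r/q+1/(qr).$$
Also $\gamma=k'/q+1/(qr)$. Hence
	$$f(\gamma)=48k'/q-3-12\,s(r,q)+r/q+(q-7)^2/(qr).$$
This computation uses only the equation $qk-k'r=1$, which remains valid when
$k$ and $r$ are replaced by $k-k'$ and $r-q$. Since $s(r-q,q)=s(r,q)$,
subtraction yields (3.2.1). The same equation shows that the integer $q$ of
$\gamma^+$ is the least positive residue of $q$ modulo $r-q$.
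\end{proof}

\begin{proposition}
In the setup of Theorem~\textup{2.5}, the surface $X$ has exactly three
singular points, and $(\gamma_1,\gamma_2,\gamma_3)$, $v$, and $\alpha$ are
given by one of the rows of \textup{(3.1.1)}.
\end{proposition}

\begin{proof}
Since $X$ is klt and $-K_X$ is ample, $X$ is rational. Its Picard number is
$1$, so $e_{\rm top}(X)=3$. Take the minimal resolution of the points of
kind (b), and let $\mu$ be the number of exceptional curves. This operation
preserves $K_X^2$ and $\chi(\cO_X)$, and adds $\mu$ to $e_{\rm top}$. Apply
(2.2.1) to the new surface with $D=0$. A point of kind (a) contributes
$(r-1)/(4r)+s(k,r)$, because
$1/(1-e^{2i\phi})=(1+i\cot\phi)/2$. We obtain
$$\textstyle 9=\mu+\alpha^2v+\sum\bigl(2(1-1/r_i)+12\,s(k_i,r_i)\bigr).$$
Write $\alpha^2v=(\sigma-7)^2v+12\sigma v-48v$, and apply (2.5.1) to the
last two terms. As $f(1)=34$, the equation becomes
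$$\textstyle\mu+(\sigma-7)^2v+\sum_{i\le3}f(\gamma_i)
 +\sum_{i>3}\bigl(f(\gamma_i)-f(1)\bigr)=39.\eqno(3.3.1)$$

Let $(a_i,b_i]$ be the interval in which Theorem~2.5 places $\gamma_i$; for
$i>3$, take $(\frac56,1]$. Set $e_i:=f(\gamma_i)-f(b_i)$. Since
$12\,s(1,r)=(r-1)(r-2)/r$ and $s(2,5)=0$, we have
$$f(\tfrac12)=17,\quad f(\tfrac25)=\tfrac{82}5,\quad f(\tfrac13)=12,\quad
 f(\tfrac14)=10,\quad f(\tfrac15)=\tfrac{46}5.$$
Set $T:=(\sigma-7)^2/\sigma$ and $\theta:=1-1/r_1-1/r_2-1/r_3$. Note that
$T$ increases with $\sigma$ for $\sigma\ge7$; so $0<T\le36/13$. Owing to
(2.5.1), Equation (3.3.1) reads
$$\mu+T\theta+e_1+e_2+e_3+\sum_{i>3}\bigl(e_i+T(1-1/r_i)\bigr)
 =\begin{cases}3/5&\text{in case (A)},\\4/5&\text{in case (B)}.\end{cases}
 \eqno(3.3.2)$$

Let's estimate the $e_i$. In Lemma~3.2, the fractions $\gamma^-$ and
$\gamma^+$ are the neighbors of $\gamma$ in the Farey sequence of order $r$.
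Also, $a_i$ and $b_i$ are Farey neighbors. So, if $a_i<\gamma<b_i$, then $r$
exceeds their denominators, and $a_i\le\gamma^-<\gamma^+\le b_i$. Hence
finitely many \emph{steps} $\gamma\mapsto\gamma^+$ lead from $\gamma_i$ to
$b_i$. Call the number (3.2.1) the \emph{cost} of a step; then $e_i$ is the
sum of the costs. By (2.3.1) and Lemma~3.2, every step has $q\le\sigma$.
Thus $q\le13$ in case (A), and $q\le11$ in case (B).

Consider a step that does not land on $b_i$. Every fraction in $[a_i,b_i)$
has denominator at least $3$, and every fraction in $(a_i,b_i)$ has
denominator at least $7$. So $3\le q\le13$ and $r-q\ge7$. Hence the cost is
at least
	$$1-\frac{(q-7)^2}{7(q+7)}\ge\frac{26}{35}.\eqno(3.3.3)$$

Consider a step that lands on $b_i$. Then $q$ is the denominator of $a_i$
plus a nonnegative multiple of the denominator of $b_i$. For $i\le3$, here
are all the possibilities; note that $b_i=1/2$ occurs only in case (B).
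$$\renewcommand{\arraystretch}{1.3}
\begin{array}{c|l|l|l}
 b_i&q&\gamma&\text{cost}\\ \hline
 1/2&5,\ 7,\ 9,\ 11&3/7,\ 4/9,\ 5/11,\ 6/13&5/7,\ 1,\ 9/11,\ 5/13\\
 2/5&3,\ 8,\ 13&3/8,\ 5/13,\ 7/18&3/5,\ 64/65,\ 3/5\\
 1/3&4,\ 7,\ 10,\ 13&2/7,\ 3/10,\ 4/13,\ 5/16&4/7,\ 1,\ 10/13,\ 1/4\\
 1/4&5,\ 9,\ 13&2/9,\ 3/13,\ 4/17&8/9,\ 12/13,\ 8/17\\
 1/5&6,\ 11&2/11,\ 3/16&54/55,\ 4/5
\end{array}\eqno(3.3.4)$$
In particular, $e_1,\,e_2,\,e_3\ge0$.

Next, let's prove $n=3$. Take $i>3$. The last step starts at $q/(q+1)$,
where $6\le q\le\sigma$ and $q+1\le r_i$. The earlier steps have positive
cost. So
$$e_i+T(1-1/r_i)\ge1-\frac{(q-7)^2}{q+1}+\frac{Tq}{q+1}.$$
If $q\ge7$, then $Tq\ge(q-7)^2$, and the right side is at least $1$. If
$q=6$, then it is $6(1+T)/7$. On the other hand, $\theta\ge-1/30$, and so
$T\theta\ge-T/30>-1/10$. Thus, if $n>3$, then the left side of (3.3.2)
exceeds $4/5$, which is impossible. Hence $n=3$, and (2.5.1) becomes
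	$$v=1-\gamma_1-\gamma_2-\gamma_3\quad\text{and}\quad\sigma=\theta/v.
	\eqno(3.3.5)$$

Assume case (A). Then $\theta\ge1-\frac15-\frac13-\frac14=\frac{13}{60}$. If
some step had $q=13$, then we would have $T=36/13$ and $T\theta\ge3/5$; as
the step has positive cost, (3.3.2) would fail. So no step has $q=13$. Also,
the total cost is less than $3/5$, since $T\theta>0$. By (3.3.3) and
(3.3.4), the only possible step is $\frac27\mapsto\frac13$. But the triple
$(\frac25,\frac27,\frac14)$ has $\sigma=19/3$, whereas $\sigma>7$. So there
are no steps, and the triple is $(\frac25,\frac13,\frac14)$.

Assume case (B). Since $v>0$ and $\gamma_3>\frac16$, we cannot have both
$\gamma_1=\frac12$ and $\gamma_2=\frac13$. So there is at least one step,
and $\theta\ge1-\frac12-\frac17-\frac15>0$. Hence the total cost is less
than $4/5$. As $q\le11$, any two steps cost at least
$\frac5{13}+\frac47>\frac45$. So there is exactly one step, and (3.3.4)
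leaves four triples:
$$(\tfrac12,\tfrac27,\tfrac15),\quad(\tfrac37,\tfrac13,\tfrac15),\quad
 (\tfrac12,\tfrac4{13},\tfrac15),\quad(\tfrac6{13},\tfrac13,\tfrac15).$$
The third has $v<0$, and the fourth has $\sigma=76$. So only the first two
can occur.

For the three triples found, (3.3.5) gives the values of $v$ and $\alpha$
in (3.1.1). It also gives $T\theta=3/5$, $8/35$, and $3/35$, while the total
costs are $0$, $4/7$, and $5/7$. So (3.3.2) yields $\mu=0$. Thus $X$ has no
point of kind (b).
\end{proof}

\begin{theorem}
Let $\F$ be a foliation, with canonical singularities, of a smooth
projective surface $Y$. Then $6<\alpha(\F)<\infty$ if and only if $\F$ is
birational to $\F_1$, $\F_2$, or $\F_3$. Furthermore,
	$$\alpha(\F_1)=12,\qquad\alpha(\F_2)=10,\qquad\alpha(\F_3)=15/2.$$
In particular, assume $K_Y+tK_\F$ is big for some $t\ge0$, and $\F$ is
birational to no $\F_i$. Then $K_Y+6K_\F$ is pseudo-effective, and
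$K_Y+tK_\F$ is big for every $t>6$.
\end{theorem}

\begin{proof}
Assume $6<\alpha(\F)<\infty$, and take $X$ as in Proposition~2.4. By
Proposition~3.3, its invariants are those of some row $i$ of (3.1.1). Let's
prove $(X,\F)\cong(X_i,\F_i)$.

First, we find the class group. Set $d:=r_1r_2r_3$; so $d$ is $60$, $70$, or
$105$. The Picard group of the minimal resolution of $X$ is a unimodular
lattice. The exceptional curves span a sublattice of corank $1$ and
discriminant $\pm d$, and the quotient is $\Cl(X)$. Let $\tau$ be the order
of its torsion subgroup. Then $\tau^2$ divides $d$, and $\Cl(X)$ is
generated modulo torsion by an ample class $L$ with $L^2=\tau^2/d$. If $d$
is $70$ or $105$, then plainly $\tau=1$. If $d=60$, then $\tau=1$ because
$L^2\le K_\F^2=1/60$. Thus $\Cl(X)=\IZ L$. Moreover, $K_\F\sim jL$, where
$j=1$ for $i=1,\,2$ and $j=2$ for $i=3$.

Set $R:=\bigoplus_{m\ge0}H^0(\cO_X(mL))$; so $X=\operatorname{Proj}R$. Since
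$j$ is prime to $d$, the characters of $L$ at the singular points are
determined by those of $K_\F$, and so by the fractions $\gamma$. Also
$\chi(\cO_X)=1$. Hence, by (2.2.1) and vanishing, the row of (3.1.1)
determines the Hilbert function of $R$. It is therefore the Hilbert function
of the graded ring of $X_i$.

For each weight $w$ of a variable of $X_i$, we have $\dim R_w=1$. Choose a
basis element $x_w$, and let $C_w$ be its divisor. Then $C_w$ is reduced and
irreducible, because $w$ is not a sum of two positive degrees in which $R$
is nonzero. We have
\begin{align*}
C_3\cdot C_4&=1/5,&C_3\cdot C_5&=1/4&&\text{if }i=1;\\
C_4\cdot C_5&=2/7,&C_4\cdot C_7&=2/5&&\text{if }i=2;\\
C_3\cdot C_5&=1/7,&C_3\cdot C_7&=1/5&&\text{if }i=3.
\end{align*}
A local intersection number at a point of order $r$ lies in $\frac1r\IZ$,
and the three orders are pairwise coprime. So two distinct curves whose
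intersection number is less than $1$, with denominator $r_k$, meet only at
the point of order $r_k$. Hence, in each line above, the three curves have
no common point. As $L$ is ample, the three sections define a finite map to
a weighted projective plane. So they are algebraically independent.

If $i$ is $1$ or $3$, then the Hilbert function now shows that $R$ is the
polynomial ring on these sections. Thus $X\cong X_i$.

If $i=2$, set $S:=\IC[x_4,x_5,x_7]$. Then $x_6$ is integral over $S$, but is
not in $S$ as $S_6=0$. So $x_6$ is not in the fraction field of $S$, and the
sum $S+x_6S$ is direct. It has the Hilbert function of $R$; so it is $R$.
Hence $R$ is defined by one relation, $x_6^2=ax_5x_7+bx_4^3$. Both $a$ and
$b$ are nonzero, since the $C_w$ are distinct prime divisors. Thus
$X\cong X_2$.

Next, we find the foliation. Let $U$ be $\operatorname{Spec}R$ minus the
vertex. Then $U$ is smooth, and $H^1(\cO_U)=0$ since $R$ is Cohen--Macaulay
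of dimension $3$. The foliation is given by a section of weight $j$ of
$T_U/\cO_U\mathcal E$. So this section lifts to a derivation $\delta$ of $R$
of weight $j$.

Each $R_{w+j}$ has dimension $1$. So $\delta$ differs from $\delta_i$ only
in the constant coefficients of its terms. If $i$ is $1$ or $3$, then no
coefficient is zero, because $\F$ is regular on the charts at the three
vertices. If $i=2$, then $\delta H=0$; so the first and fourth coefficients
are equal, as are the second and third. They are nonzero, because $\F$ is
regular on the charts at the points of orders $5$ and $7$. In every case,
rescaling the variables turns $\delta$ into $\delta_i$. If $i=2$, then the
rescaled relation is killed by $\delta_2$, and so is again a multiple of
$H$. Thus $(X,\F)\cong(X_i,\F_i)$, and $\alpha(\F)=\alpha_i$.

Conversely, $6<\alpha(\F_i)<\infty$ by (3.1.2). So, by what we just proved,
there is a $k$ such that $\F_i$ is birational to $\F_k$ and
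$\alpha(\F_i)=\alpha_k$. The three volumes in (3.1.1) are distinct; hence,
$k=i$.

Finally, under the last hypotheses, $\alpha(\F)\le6$. So $K_6$ and $K_\F$
are pseudo-effective by \S\,2.1, and $K_{t'}$ is big for all large $t'$. For
$t>6$, the class $K_t$ is a positive combination of $K_6$ and such a
$K_{t'}$; so it is big.
\end{proof}

\begin{proposition}
There are uncountably many birational classes of foliations of general type
with threshold $6$.
\end{proposition}

\begin{proof}
Let $c\in\IC$ be transcendental. On $\IP(1,2,3)$, consider the foliation
$\F$ given by the equation $u'''=(u')^2+cu^4$, that is, by
	$$\delta:=x_2\partial_1+x_3\partial_2+(x_2^2+cx_1^4)\partial_3.$$
It is regular on the charts at the two singular points of the surface. Its
own singular points are represented by the zeros $(\xi,\xi,2\xi)$ of
$\delta-\mathcal E$, where $c\xi^3+\xi=6$. There, the linear part has the
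characteristic polynomial
	$$(z-1)(z^2+7z+18-2\xi).$$
So the ratio $\lambda$ of the eigenvalues of $\F$ satisfies
$\lambda+\lambda^{-1}+2=49/(18-2\xi)$. Since $\xi$ is transcendental, so is
$\lambda$. Hence the singularities are reduced.

Now, $K_\F=\cO(1)$, and the anticanonical class is $\cO(6)$. As in \S\,3.1,
it follows that $\F$ has volume $1/6$ and that $6\le\alpha(\F)<\infty$. No
$\F_i$ has this volume. So $\alpha(\F)=6$ by Theorem~3.4.

Blowing up a regular point introduces the ratio $-1$. Blowing up a reduced
point with ratio $\lambda\ne0$ replaces it by two points with ratios
$\lambda-1$ and $\lambda^{-1}-1$. Hence the subfield of $\IC$ generated by
all the ratios on a reduced model is a birational invariant. For our $\F$,
the algebraic closure of this subfield is that of $\IQ(c)$. As $c$ varies,
uncountably many such closures arise.
\end{proof}

\begin{remark}
The effective threshold of Pereira and Svaldi is the largest $\ve$ such that
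$K_\F+\ve N_\F^*$ is pseudo-effective, where $N^*_\F=K_Y-K_\F$. If
$0<\alpha(\F)<\infty$, then it equals $1/(1+\alpha(\F))$. So Theorem~3.4 and
Proposition~3.5 say that its four smallest positive values are
	$$1/13,\qquad1/11,\qquad2/17,\qquad1/7.$$
No $\F_i$ has a rational first integral, since each has a singular point
with a nonreal ratio of eigenvalues. Hence every foliation with a rational
first integral and with finite threshold satisfies $\alpha(\F)\le6$.

The bound $\alpha(\F)\le12$ reappears in Theorem~2.5. It belongs to
\cite{T}, and no novelty is claimed here for it or for its sharpness. The
new assertions are the gaps between $6$ and $12$ and the classification of
the foliations in that range.

Several tools are also borrowed. The role of the number $5$ in Lemma~2.3 was
found by Spicer and Svaldi \cite{SS}. Local Riemann--Roch terms for the
multiples of $K_\F$ were studied by Hacon and Langer \cite{HL}. Recovering a
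list of quotient singularities from a few Euler characteristics, with the
help of Farey intervals, is a method familiar from the theory of threefolds;
see Reid \cite{R} and Chen and Chen \cite{CC}.

The argument stops at $6$ because it needs the equation $\Phi(6)=4$. It does
not classify the foliations with threshold exactly $6$, nor does it
determine which thresholds below $6$ occur.
\end{remark}

\end{document}
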